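\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\prim}{\textup{prim}}
\newcommand{\pr}{\textup{pr}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Arithmetic Monodromy and the Tube Conjecture]{Arithmetic Monodromy of Hyperplane Sections and Clemens' Tube Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

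\begin{abstract}
We prove that the monodromy group of the hyperplane sections of a smooth complex projective variety, acting on vanishing homology, is either finite or of finite index in the group of integral isometries. There is no hypothesis on the variety or on its embedding. We deduce Clemens' conjecture in every dimension: if the vanishing homology is nonzero, the tubes over a single primitive vanishing cycle span the primitive homology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X\subseteq\PP^N$ be a smooth connected projective variety of dimension $n$ over $\C$. Write $X^*$ for its dual variety and $U=(\PP^N)^*\setminus X^*$. Let $Y$ be the hyperplane section at a base point of $U$. The group $\pi_1(U)$ acts on the vanishing homology
\[
V=\ker\big(H_{n-1}(Y,\Q)\to H_{n-1}(X,\Q)\big),
\]
which we assume to be nonzero throughout. Its image is the \emph{monodromy group} $\Gamma$. It preserves the intersection form and the lattice $V_\Z$ generated by the \emph{primitive vanishing cycles}, the monodromy conjugates of the vanishing sphere of a node.

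If a loop $g$ fixes $\alpha\in V$, then transporting $\alpha$ along $g$ sweeps out a \emph{tube class}
\[
\tau(g,\alpha)\in H_n(X,\Q)/H_n(Y,\Q)\cong H_n(X,\Q)_{\prim}.
\]
Schnell \cite{Sch} showed that these classes span the primitive homology when both $g$ and $\alpha$ vary. Clemens conjectured that one $\alpha$ is enough (cf.\ \cite{Z1,Z2}).

\begin{conjecture}[Clemens]\label{conj}
For a fixed primitive vanishing cycle $\delta$, the classes $\tau(g,\delta)$ with $g\delta=\delta$ span $H_n(X,\Q)_{\prim}$.
\end{conjecture}

Fu \cite{Fu} proved this for curves. Zhang proved it for cubic threefolds \cite{Z1}, where $\Gamma$ is the Weyl group of $E_6$, and then for hypersurfaces in $\PP^4$ \cite{Z2}. In general the stabilizer of $\delta$ has infinite index, and the conjecture turns on the size of $\Gamma$.

\begin{question}\label{q}
When $\Gamma$ is infinite, is it an arithmetic group?
\end{question}

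\subsection{Monodromy of Hyperplane Sections}
Question \ref{q} is the basic case of the question of Griffiths and Schmid \cite{GS} on the arithmeticity of monodromy. For general families the answer is negative, even when one local monodromy is a Picard--Lefschetz transformation \cite{BT,FMS}. For hyperplane sections, Deligne \cite{De} determined the Zariski closure of $\Gamma$. Beauville \cite{Be} computed $\Gamma$ for hypersurfaces and complete intersections, using theorems of Ebeling \cite{Eb} and Janssen \cite{Ja}. When $n$ is odd, that method needs a hyperplane section with a sufficiently deep singularity. A variety of small codimension has no reason to possess one. We answer the question for all varieties.

\begin{theorem}[cf.\ Section \ref{sec:arith}]\label{thmA}
The group $\Gamma$ is finite or has finite index in the isometry group of $V_\Z$. If $n$ is odd and $\Gamma$ is infinite, then $\dim V\ge5$ and both indices of inertia of $V$ are at least $2$.
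\end{theorem}

For even $n$ the form is alternating, and the theorem is a short deduction from Janssen's. The substance is the case of odd $n$, where $\Gamma$ is generated by reflections. No purely algebraic argument can work there, since simply laced Coxeter groups give many Zariski dense reflection groups of infinite index. We do not compute the index.

\subsection{Tube Mapping}
Theorem \ref{thmA} implies Conjecture \ref{conj} in a stronger form.

\begin{theorem}[cf.\ Section \ref{sec:tube}]\label{thmB}
For every nonzero $\alpha\in V$, the classes $\tau(g,\alpha)$ with $g\alpha=\alpha$ span $H_n(X,\Q)_{\prim}$.
\end{theorem}

For odd $n$, let $\mathcal T_v\to U$ be the covering space of primitive vanishing cycles. The tube mapping is the map on fundamental groups induced by Zhao's topological Abel--Jacobi map \cite{Zhao}; see \cite[Section 6]{Z1}. Hence:

\begin{corollary}
For odd $n$, the topological Abel--Jacobi map $\mathcal T_v\to J_{\prim}(X)$ sends $\pi_1(\mathcal T_v)$ onto a subgroup of finite index.
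\end{corollary}

\subsection{Three Vanishing Cycles at a Time}
Suppose $n$ is odd and $\Gamma$ is infinite and not arithmetic. We show that vanishing cycles with small intersection numbers then generate groups that preserve certain convex cones. This property can be tested on three generators at a time. A maximum principle on a general $\PP^3\subseteq(\PP^N)^*$ propagates any such property from the local monodromy groups to $\Gamma$. So $\Gamma$ preserves a convex cone and is a Coxeter group. This contradicts a theorem of Py \cite{Py} on K\"ahler groups.

Several ideas have precedents. The use of Helly-type properties of generators goes back to Serre and Farb \cite{Fa}. The maximum principle was suggested by the wall-crossing of vanishing cycles in \cite{CV}. The enlargement of unipotent subgroups is in the spirit of \cite{SV}. Our local analysis adapts Gabrielov's method of polar curves \cite{Ga} to non-isolated singularities.

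\subsection*{Outline}
Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:refl} contains the group theory, Section \ref{sec:max} the maximum principle, and Section \ref{sec:local} the local analysis. Theorems \ref{thmA} and \ref{thmB} are proved in Sections \ref{sec:arith} and \ref{sec:tube}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Vanishing Cycles}
Let $\Delta\subset V_\Z$ be the set of primitive vanishing cycles, with both signs. We call its elements simply vanishing cycles. The following facts are classical \cite[Chapters 2, 3]{Vo}. Since $V\ne0$, the variety $X^*$ is an irreducible hypersurface. The set $\Delta$ spans $V$ and is one orbit up to sign. The intersection form on $V$ is nondegenerate. A meridian of $X^*$ acts by a Picard--Lefschetz transformation $s_\delta$ with $\delta\in\Delta$. These transformations generate $\Gamma$, which acts absolutely irreducibly.

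For $S\subset\Delta$, let $\Gamma_S$ be the group generated by the $s_\delta$ with $\delta\in S$. For odd $n$ we normalize the sign of the form so that
\[
(\delta,\delta)=2,\qquad s_\delta(x)=x-(x,\delta)\delta.
\]

\subsection{Singular Hyperplane Sections}
For $s\in(\PP^N)^*$, let $Y_s$ be the corresponding section. The \emph{local monodromy group} $G_s\subseteq\Gamma$ is the image of $\pi_1(B\cap U)$, where $B$ is a small ball around $s$. It is defined up to conjugacy.

\begin{lemma}\label{lem:slice}
Let $n\ge2$ and $k\in\{2,3\}$, and let $\PP^k\subseteq(\PP^N)^*$ be a general linear subspace. For $s\in\PP^k\cap X^*$, the singular locus of $Y_s$ has dimension at most $k-2$, and the Hessian at each singular point has corank at most $k-1$.
\end{lemma}

\begin{proof}
The conormal variety $C$ of $X$ is smooth and irreducible of dimension $N-1$, and $\gamma:C\to X^*$ is birational. The fiber over $s$ is the singular scheme of $Y_s$, whose tangent spaces are the kernels of the Hessians. The locus of fibers of dimension at least $j>0$ has preimage of dimension at most $N-2$. So it has codimension at least $j+2$ in $(\PP^N)^*$. Finally, $\gamma^{-1}(\PP^k)$ is smooth of dimension $k-1$ by Bertini's theorem, and it contains the fiber.
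\end{proof}

In particular, over a general plane all singularities are isolated and of type $A$. For odd $n$ their Milnor lattices are definite, so the groups $G_s$ are finite there.

\subsection{Discrete Groups}
We use the following theorems.

\begin{theorem}[Deligne {\cite[4.4]{De}}]\label{thm:deligne}
For odd $n$, the group $\Gamma$ is finite or Zariski dense in $O(V)$.
\end{theorem}

\begin{theorem}[Janssen \cite{Ja}]\label{thm:janssen}
For even $n$, if two vanishing cycles have intersection number $1$, then $\Gamma$ has finite index in $Sp(V_\Z)$.
\end{theorem}

\begin{theorem}[Benoist--Miquel \cite{BM}]\label{thm:BM}
Let $G$ be a semisimple real algebraic group of real rank at least $2$. A discrete Zariski dense subgroup that contains an irreducible lattice of a nontrivial horospherical subgroup is a lattice in $G$.
\end{theorem}

Here \emph{irreducible} means meeting every proper normal subgroup of $G$ trivially. The theorem extends earlier work of Raghunathan, Venkataramana and Oh.

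\begin{theorem}[Py \cite{Py}]\label{thm:Py}
Let $M$ be a compact K\"ahler manifold, and let $\rho$ be a homomorphism from $\pi_1(M)$ to a finitely generated Coxeter group. There are a finite cover $M_0$ and finitely many fibrations $p_i:M_0\to C_i$ onto hyperbolic orbifold curves such that $\rho|_{\pi_1(M_0)}$ factors through the natural map to $H_1(M_0,\Z)\times\prod_i\pi_1^{\rm orb}(C_i)$.
\end{theorem}

\section{Reflection Groups}\label{sec:refl}

In this section $n$ is odd.

\subsection{Small Sets and Cusps}

\begin{definition}
A finite set $S\subset\Delta$ is \emph{small} if $|(\alpha,\beta)|\le2$ for all $\alpha,\beta\in S$. A \emph{cusp} is a vector $\alpha-\beta$, where $\alpha\ne\beta$ are vanishing cycles with $(\alpha,\beta)=2$.
\end{definition}

For an isotropic vector $e$ and $v\in e^\perp/e$, define the isometry
\[
E(e,v)z=z+(z,v)e-(z,e)v-\tfrac12(v,v)(z,e)e.
\]
The map $v\mapsto E(e,v)$ is a homomorphism. A cusp $e=\alpha-\beta$ is isotropic and orthogonal to $\alpha$, and $s_\alpha s_\beta=E(e,\alpha)$. Hence
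\begin{equation}\label{eq:unip}
(s_\alpha s_\beta)^mz=z+m(z,\alpha)e-m(z,e)\alpha-m^2(z,e)e .
\end{equation}

\begin{lemma}\label{lem:small}
Let $S$ be small. If its span is positive definite, then $\Gamma_S$ is finite. Otherwise $S$ has a subset $A$ whose span is semidefinite and degenerate, and the set $\Gamma_AA$ contains a pair whose difference is a cusp.
\end{lemma}

\begin{proof}
The first assertion is clear. For the second, let $A=\{\alpha_i\}$ be minimal among the linearly independent subsets whose span is not positive definite. If $|A|=2$, the span is semidefinite and degenerate because $S$ is small.

If $|A|\ge3$, we use Ovsienko's argument \cite[1.0]{Ri}. Take an integral vector $x=\sum x_i\alpha_i\ne0$ with $(x,x)\le0$ and $\sum|x_i|$ minimal. No $x_i$ vanishes, and after changing signs all are positive. By minimality $x-\alpha_i$ has norm at least $2$, so $2(x,\alpha_i)\le(x,x)$. Therefore $2(x,x)\le(x,x)\sum x_i$. As $\sum x_i\ge3$, we get $(x,x)=0$, and then $(x,\alpha_i)=0$ for all $i$. The span of $A$ has a positive definite hyperplane and a nonzero radical, so it is semidefinite.

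The set $\Gamma_AA$ is finite modulo the radical. If it were finite, the radical would have a $\Gamma_A$-invariant complement, and this complement would contain $A$, which is absurd. So two distinct elements of $\Gamma_AA$ agree modulo the radical. Their product is $2$.
\end{proof}

For the rest of the section, assume that $\Gamma$ is infinite, that $\dim V\ge5$, and that a cusp $e=\alpha_0-\beta_0$ exists. Put $\Xi=\Gamma e$. By Theorem \ref{thm:deligne}, $\Xi$ is Zariski dense in the isotropic cone. By \eqref{eq:unip}, each $\xi\in\Xi$ has a unipotent element $u_\xi\in\Gamma$ with
\begin{equation}\label{eq:limit}
m^{-2}u_\xi^mz\longrightarrow-(z,\xi)\xi\qquad(m\to\infty).
\end{equation}

\subsection{A Criterion for Arithmeticity}

\begin{definition}
A nondegenerate subspace $W\subseteq V$ is \emph{full} if $\Gamma$ contains a subgroup of finite index of $SO(W\cap V_\Z)$, extended by the identity on $W^\perp$. We write $\pr_W$ for the orthogonal projection to $W$.
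\end{definition}

\begin{proposition}\label{prop:grow}
Let $W$ be full of dimension at least $3$. Suppose that for some $\xi_0\in\Xi$ the vector $\pr_W\xi_0$ is anisotropic and $W\cap\xi_0^\perp$ is indefinite. Then $V$ is full, and both of its indices of inertia are at least $2$.
\end{proposition}

\begin{proof}
We construct a full subspace $W'$ of dimension $\dim W+1$ with both indices at least $2$. If $W'\neq V$, then $W'$ satisfies the hypothesis for any $\xi\in\Xi$ with anisotropic projection, and such $\xi$ exist by Zariski density. So the proposition follows by induction.

Put $Q(\xi)=(\pr_W\xi,\pr_W\xi)$. We first find $\gamma\in\Gamma$ such that $\xi=\gamma e$ and $v=\gamma\alpha_0$ satisfy:
\begin{itemize}
\item[(i)] $Q(\xi)$ has the sign of $Q(\xi_0)$, so $W_1=W\cap\xi^\perp$ is nondegenerate and indefinite;
\item[(ii)] $\pr_W\xi$ and $\pr_Wv$ are independent, so $v$ is not orthogonal to $W_1$;
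\item[(iii)] if $\dim W=3$, the plane $W_1$ is anisotropic over $\Q$.
\end{itemize}
Condition (iii) holds if $-\det(W)Q(\xi)$ is a nonresidue modulo a prime $p$. Take $p$ large. When $\dim W=3$, both $W$ and $W^\perp$ have dimension at least $2$ and represent every nonzero residue. So some isotropic vector modulo $p$ satisfies this congruence condition. By strong approximation \cite{MVW}, the reduction of $\Gamma$ contains the commutator subgroup of $SO(V_\Z/p)$, which is transitive on nonzero isotropic vectors. Thus (iii) holds on a coset of the congruence subgroup of level $p$ of $\Gamma$. This coset is Zariski dense in a component of $O(V)$. It therefore contains an element $\gamma'$ that satisfies (ii) and has $(\gamma'e,\xi_0)\ne0$. Take $\gamma=u_{\xi_0}^m\gamma'$, with $m$ a large multiple of $p$. Then (i) follows from \eqref{eq:limit}, and (ii) fails for only finitely many $m$.

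The group $\Gamma$ contains a subgroup $L$ of finite index of $SO(W_1\cap V_\Z)$ that fixes $W_1^\perp$, and in particular $\xi$. The action of $L$ on $W_1$ is irreducible over $\Q$. This follows from Borel's density theorem if $\dim W_1\ge3$, and from (iii) and Dirichlet's unit theorem if $\dim W_1=2$. The subspace
\[
T=\{x\in\xi^\perp/\xi:\ E(\xi,mx)\in\Gamma\text{ for some }m\ge1\}
\]
is $L$-stable and contains $v$. By (ii) it contains a nonzero vector $gv-v\in W_1$ with $g\in L$. Hence it contains $W_1$.

Choose $\delta\in\Delta$ with $(\delta,\xi)\ne0$, and let $H$ be the hyperbolic plane spanned by $\xi$ and $\delta$. Let $W_2\subset H^\perp$ correspond to $W_1$ under $H^\perp\cong\xi^\perp/\xi$, and put $W'=H\oplus W_2$. Since $s_\delta$ fixes $H^\perp$, the group $\Gamma$ contains lattices in both $E(\xi,W_2)$ and $E(s_\delta\xi,W_2)$. These are opposite horospherical subgroups of $SO(W')$, which has real rank at least $2$. So the two lattices generate a Zariski dense subgroup. They are irreducible: this is automatic if $\dim W'\ge5$, and it is (iii) if $\dim W'=4$. By Theorem \ref{thm:BM}, $W'$ is full.
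\end{proof}

\subsection{Invariant Cones}
For nonzero $x,y\in V_\R$, write $x\sim y$ if
\[
(\xi,x)(\xi,y)\ge0\quad\text{for all }\xi\in\Xi .
\]

\begin{lemma}\label{lem:class}
This is a $\Gamma$-invariant equivalence relation. Each class $[x]$, together with $0$, is a closed convex cone that contains no line.
\end{lemma}

\begin{proof}
Suppose $x\sim y\sim z$, and let $\xi\in\Xi$. Choose $\xi'\in\Xi$ orthogonal to neither $\xi$ nor $y$. The polynomial $m\mapsto(u_\xi^m\xi',y)$ is nonzero, so $(u_\xi^m\xi',x)(u_\xi^m\xi',z)\ge0$ for large $m$. By \eqref{eq:limit}, $(\xi,x)(\xi,z)\ge0$. This proves transitivity. We have $x\not\sim-x$ because $\Xi$ spans $V$. The rest is immediate.
\end{proof}

\begin{definition}
A subgroup $G\subseteq\Gamma$ is \emph{tame} if it preserves $[\alpha-\beta]$ whenever $\alpha\neq\beta$ are vanishing cycles with $s_\alpha,s_\beta\in G$ and $(\alpha,\beta)\ge2$.
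\end{definition}

Subgroups and conjugates of tame groups are tame. We divide a set $S\subset\Delta$ into \emph{components} by joining non-orthogonal elements.

\begin{lemma}\label{lem:propagate}
Let $S$ be finite. Suppose that each component $S_i$, with span $V_i$, satisfies one of the following:
\begin{itemize}
\item[(a)] $V_i$ is semidefinite;
\item[(b)] $\Gamma_{S_i}$ preserves $[x]$ for some $x\in V_i$ that is not orthogonal to $V_i$.
\end{itemize}
Then $\Gamma_S$ is tame.
\end{lemma}

\begin{proof}
Let $\alpha,\beta$ be as in the definition. Then $\alpha\in\sum V_i$, so $\alpha$ is not orthogonal to some $V_i$. Since $s_\alpha$ and $s_\beta$ preserve $V_i$, we get $\alpha\in V_i$, and then $\beta\in V_i$. In case (a), $\alpha-\beta$ lies in the radical of $V_i$ and is fixed by $\Gamma_S$.

In case (b), the other components fix $x$, so $\Gamma_S$ preserves $\mathcal C=[x]$. The span of $\mathcal C$ is invariant and not orthogonal to $S_i$. By connectedness it contains $V_i$. It suffices to show that $\alpha-\beta\in\pm\mathcal C$. If $(\alpha,\beta)=2$, apply \eqref{eq:unip} to some $z\in\mathcal C$ with $(z,\alpha)\ne0$, rescale, and let $m\to\infty$. If $(\alpha,\beta)>2$, the plane spanned by $\alpha,\beta$ is indefinite, and $s_\alpha s_\beta$ acts on it with positive eigenvalues different from $1$. Iterating it on a general element of $\mathcal C$ gives an isotropic vector $y$ of this plane in $\mathcal C$. The vectors $y$ and $s_\alpha y$ bound one of the two cones of negative vectors in the plane. That cone contains $\alpha-\beta$ or $\beta-\alpha$.
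\end{proof}

\begin{proposition}\label{prop:tame}
Suppose that no full subspace satisfies the hypothesis of Proposition \ref{prop:grow}. Then:
\begin{itemize}
\item[(1)] $\Gamma_S$ is tame for every small set $S$;
\item[(2)] if $S$ is finite and $\Gamma_T$ is tame for all $T\subseteq S$ with $|T|\le3$, then $\Gamma_S$ is tame.
\end{itemize}
\end{proposition}

\begin{proof}
(1) We prove by induction on $|S|$ that a small connected set with indefinite span satisfies (b). Let $S'\subseteq S$ be minimal with indefinite span $W$. By minimality $S'$ is linearly independent and $W$ is nondegenerate. Each hyperplane spanned by a subset of $S'$ is semidefinite. So $W$ has signature $(k,1)$, and $k\ge2$ because $S$ is small.

For the same reason, the vectors of the basis dual to $S'$ have nonpositive norm. They are the vertices of a simplex of finite volume in the hyperbolic space of $W$, bounded by the mirrors of $S'$. A chamber of the discrete group $\Gamma_{S'}$ lies in this simplex. Hence $\Gamma_{S'}$ has finite covolume, and $W$ is full.

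By our assumption, $\pr_W\xi$ has nonpositive norm for every $\xi\in\Xi$. So $(\xi,\cdot)$ does not change sign on the closed future cone of $W$. The nonzero vectors of this cone therefore lie in one class, which $\Gamma_{S'}$ preserves.

Lemma \ref{lem:small} gives a subset $A\subset S'$ and a cusp $x$ arising from $\Gamma_AA$. The subset is proper because $W$ is nondegenerate. The vector $x$ is isotropic in $W$, so $\Gamma_{S'}$ preserves $[x]$. For $\delta\in S\setminus S'$, the set $A\cup\{\delta\}$ has fewer elements than $S$. By induction and Lemma \ref{lem:propagate} it generates a tame group, so $s_\delta$ also preserves $[x]$. Finally, $x$ is not orthogonal to $W$. This proves (b), and (1) follows from Lemma \ref{lem:propagate}.

(2) A small component satisfies (a) or (b), as we have just seen. Any other component contains, after a change of sign, a pair with $(\alpha,\beta)\ge3$. For each $\delta\in S$ the group $\Gamma_{\{\alpha,\beta,\delta\}}$ is tame, so $s_\delta$ preserves $[\alpha-\beta]$. Since $(\alpha-\beta,\alpha)\ne0$, condition (b) holds.
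\end{proof}

\section{A Maximum Principle}\label{sec:max}

In this section $n\ge2$ has either parity.

\begin{proposition}\label{prop:max}
Let $k\in\{2,3\}$, and let $\mathcal F$ be a family of subgroups of $\Gamma$ that is closed under conjugation and under passing to subgroups. Assume:
\begin{itemize}
\item[(1)] if $S\subset\Delta$ is finite and $\Gamma_T\in\mathcal F$ for all $T\subseteq S$ with $|T|\le k$, then $\Gamma_S\in\mathcal F$;
\item[(2)] $G_s\in\mathcal F$ for all $s$ in a general $\PP^k\subseteq(\PP^N)^*$.
\end{itemize}
Then $\Gamma\in\mathcal F$.
\end{proposition}

\begin{proof}
Choose coordinates $[t:w]$ on $\PP^k$, with $t\in\C^k$ and $[0:1]\notin X^*$. Then $X^*\cap\PP^k$ is defined by a reduced polynomial that is monic in $w$. Let $h(t)$ be its discriminant, and let $m=\deg h$. For $h(t)\ne0$ the zeros $w_i(t)$ are distinct, and they are locally holomorphic in $t$.

Let $B\subset\C$ be a closed round disc. The loops around the zeros in $B$, taken inside a slightly larger disc, generate a subgroup of $\Gamma$. Call $(t,B)$ \emph{bad} if this subgroup is not in $\mathcal F$. Suppose $\Gamma\notin\mathcal F$. By Zariski's theorem on fundamental groups, a disc containing all the zeros is bad.

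Fix $0<\eta<1/m$ and consider the function
\[
\Phi(t,B)=\frac{\operatorname{radius}(B)}{|h(t)|^{\eta}\,\|t\|^{1-m\eta}},
\]
which is invariant under scaling $t$ and $B$ together. On $\|t\|=1$, the radii of bad discs are bounded below by a positive constant. Otherwise bad discs would shrink to a point $s\in X^*$, and their groups would be conjugate into $G_s$. So on a sublevel set of $\Phi$ among bad pairs, $|h|$ is bounded below and the discs are bounded. A limit of bad pairs with $h\neq0$ is bad, since the group of the limit contains conjugates of the nearby groups. Hence $\Phi$ attains a minimum among bad pairs, say at $(t_0,B_0)$.

Join an interior point of $B_0$ to the zeros in $B_0$ by disjoint paths that lie in the interior of $B_0$, except possibly at their ends. By (1), at most $k$ of the corresponding vanishing cycles already generate a group outside $\mathcal F$. There is a nonconstant holomorphic arc $[t(z)]$ in $\PP^{k-1}$, with $t(0)=t_0$, along which these zeros move by similarities:
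\[
w_i(t(z))=a(z)w_i(t_0)+b(z),\qquad a(0)=1,\quad b(0)=0 .
\]
Indeed, this is no condition for one or two zeros. For three zeros it says that $(w_3-w_1)/(w_2-w_1)$ is constant, which is one equation on $\PP^2$.

For small $z$, the disc $B_z=a(z)B_0+b(z)$ contains the chosen zeros and small deformations of their paths. So $(t(z),B_z)$ is bad. But
\[
\log\Phi(t(z),B_z)=\text{harmonic}-(1-m\eta)\log\|t(z)\| .
\]
This function is superharmonic, and it is not harmonic because $[t(z)]$ is nonconstant. It cannot have a local minimum at $z=0$.
\end{proof}

\section{Local Monodromy in Codimension Three}\label{sec:local}

In this section $n\ge3$ is odd. We prove the statement needed for condition (2) of Proposition \ref{prop:max} with $k=3$. The singularities involved need not be simple, or even isolated.

\begin{proposition}\label{prop:local}
Suppose that $\Sigma=\operatorname{Sing}Y_s$ has dimension at most $1$ and that the Hessian has corank at most $2$ along $\Sigma$. Then $G_s=\Gamma_S$ for a finite set $S\subset\Delta$ with the following property. For each $T\subseteq S$ with $|T|\le3$, there is a small set $T'$ with $\Gamma_T\subseteq\Gamma_{T'}$.
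\end{proposition}

\subsection{Seifert Forms of Type $A$}
We recall some facts from \cite[Chapters 2, 3]{AGV}. For an isolated hypersurface singularity, the boundary map identifies the homology of the Milnor ball relative to the Milnor fiber with the Milnor lattice. We call such relative classes \emph{thimbles}. Thimbles over two different radii of the base disc have an intersection number. After transporting one radius to the other, this number is the unimodular Seifert form $\langle\cdot,\cdot\rangle$, up to sign and transposition.

For a singularity of type $A_\nu$, in any number of variables, the lattice is the root lattice in $\Z b_0\oplus\dots\oplus\Z b_\nu$. With the sign normalized,
\[
\langle x,y\rangle=\big((1-\sigma)^{-1}x,y\big),
\]
where $\sigma$ permutes the $b_i$ cyclically and $(\cdot,\cdot)$ is the standard form. In this section the word \emph{root} refers only to such lattices and their orthogonal sums. The formula gives:
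\begin{itemize}
\item[(A1)] $\langle x,y\rangle+\langle y,x\rangle=(x,y)$, and $|\langle x,y\rangle|\le1$ for roots $x,y$;
\item[(A2)] the functional $(b_i,\cdot)$ equals $\langle x,\cdot\rangle$ for the root $x=b_i-\sigma b_i$.
\end{itemize}
Transposition replaces $\sigma$ by $\sigma^{-1}$, and the monodromy is $\pm\sigma^{\pm1}$. These operations preserve roots and all the estimates below, so we do not track them.

\subsection{A Net Through the Singular Section}
Let $Y_s=\{f_0=0\}$. Take a general pencil of hyperplanes, spanned by $x_0$ and $x_1$, where $x_0$ is a general member. The base locus $\{f_0=x_0=x_1=0\}$ is smooth and misses $\Sigma$. It is an ample divisor in each $Z_c=Y_s\cap\{x_1=cx_0\}$, so $Z_c$ has isolated singularities.

At a point of $\Sigma$, no member of the pencil is tangent to $X$, and the Hessian of $Z_c$ has corank at most $1$. To see this, note that for corank at least $2$ a hyperplane must contain a two-dimensional Hessian kernel, or contain a one-dimensional kernel and be tangent to the residual quadric. Each of these, like tangency to $X$, imposes at least two conditions besides passing through the point. Since $\dim\Sigma\le1$, the bad hyperplanes have codimension at least $2$. Thus $Z_c$ has singularities of type $A$ along $\Sigma$.

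Blow up the base locus, and let $\varphi$ be the resulting map to $\PP^2$, with affine coordinates $\ell=x_1/x_0$ and $f=f_0/x_0$. Let $\Lambda$ be the line $f=0$. For small $\eps\ne0$, let $Y(w)$ be the preimage of the line
\[
f=\eps(\ell-w).
\]
It is the blow-up of a hyperplane section along the base locus, which does not affect vanishing cycles or their intersection numbers. By the local Zariski--van Kampen theorem, $G_s$ is generated by loops around those critical values $w$ whose singular points tend to $\Sigma$ as $\eps\to0$.

Call $c$ \emph{special} if a component of the discriminant of $\varphi$ other than $\Lambda$ passes through $(c,0)$, or if $\Sigma$ is not, near $Z_c$, an unramified family of singularities of constant type over $\Lambda$. There are finitely many special values, and $\infty$ is not one of them. The critical values above tend to special values. Let $G_c$ be the group generated by the loops near $c$.

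To compare these groups, fix a small radius $\rho$ and a base point $w_0$ away from the special values. Join $w_0$ to the circles $|w-c|=\rho/2$ by arcs that meet only at $w_0$. For small $\eps$ and $w$ on these arcs and circles, the critical values of $\ell$ on $Y(w)$, other than $w$ itself, are within $\rho/4$ of special values. Over $\ell=w$, the function $\ell$ has singularities of type $A$ at the points of $\Sigma\cap Z_w$. The sum $K$ of their Milnor lattices forms a local system in $w$. It is zero if $\Sigma$ is finite.

A vanishing cycle $\delta$ belonging to $c$, transported to $w_0$, lies over the disc $|\ell-c|\le\rho/4$ together with an arc ending at $w_0$. Its part over the end of the arc is a thimble, which we call its \emph{germ} $\partial\delta\in K$. Cycles belonging to different special values meet only over $w_0$, so
\begin{equation}\label{eq:germ}
(\delta,\delta')=\pm\langle\partial\delta,\partial\delta'\rangle .
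\end{equation}

\begin{lemma}\label{lem:cluster}
There are finite sets $R_c,R_c'\subset\Delta$ with $G_c=\Gamma_{R_c}=\Gamma_{R'_c}$ such that:
\begin{itemize}
\item[(1)] $R_c$ is small;
\item[(2)] $|\langle\partial\delta,y\rangle|\le1$ for all $\delta\in R_c\cup R'_c$ and all roots $y\in K$;
\item[(3)] for $\delta\in R'_c$, the germ $\partial\delta$ is a sum of at most two roots.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:local}, assuming the lemma]
Take $S=\bigcup R'_c$. By \eqref{eq:germ}, (2) and (3), we have $|(\delta,\delta')|\le2$ for $\delta\in R_c\cup R'_c$ and $\delta'\in R'_{c'}$ with $c\ne c'$. So if $T$ is not small, two of its elements lie in the same $R'_c$. Take $T'=R_c\cup(T\setminus R'_c)$. It is obtained from $R_c$ by adding at most one element, and it is small.
\end{proof}

\subsection{Proof of Lemma \ref{lem:cluster}}
We translate so that $c=0$.

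\smallskip
\noindent\textit{Step 1. The discriminant.}
Let $\mathfrak B$ be the union of Milnor balls around the points of $\Sigma\cap Z_0$, cut down to the preimage of a small bidisc. We take $\rho$ smaller than its radius. All cycles in this proof lie in $\mathfrak B$. Let $\mathcal D$ be the discriminant of $\varphi|_{\mathfrak B}$. Off $\mathcal D$, the fibers form a local system of Milnor lattices, whose stalk $E$ is a sum of lattices of type $A$. We identify thimbles with their boundaries in this local system. All lines through the origin other than $\Lambda$ induce the same Seifert form on $E$, since they give a family of singularities with constant Milnor number.

On the critical curve we have $df=\lambda\,d\ell$, with $\lambda=0$ at the points of $\Sigma$. So $\mathcal D$ consists of branches
\[
f=\kappa_j\ell^{a_j}(1+o(1)),\qquad a_j>1,\quad\kappa_j\neq0,
\]
and possibly $\Lambda$. The section $Y(w)$ is singular when its line is tangent to a branch. This happens for $\ell^{a_j-1}\approx\eps/(a_j\kappa_j)$ and $w\approx(1-1/a_j)\ell$. As $|\eps|\to0$ with $\arg\eps$ fixed, these $w$ approach finitely many \emph{critical rays}. The direction $\vartheta$ is critical exactly when
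\begin{equation}\label{eq:ray}
\arg\kappa_j+a_j\vartheta\equiv\arg\eps+\vartheta\pmod{2\pi}
\end{equation}
for some determination of some branch. Fix $\arg\eps$ so that no critical ray comes from two different exponents. Surround the critical rays by thin sectors that meet only at $0$. We take $|\eps|$ small after all other choices.

\smallskip
\noindent\textit{Step 2. One sector.}
Fix a sector. Rotate $\ell$ and $f$ so that its ray is the positive axis and $\eps>0$. Let $a$ be its exponent. Among the determinations of the branches on $|\arg\ell|<\pi$, let $J$ be the set of those with $\kappa_j>0$. They all have exponent $a$, and by \eqref{eq:ray} no other branch comes near the quadrant $\ell>0$, $f>0$. In a vertical line $\ell=\text{const}>0$, consider the thimbles that start at the branches in $J$ and run outward near the positive $f$-axis. They span a sublattice $E_J\subseteq E$.

We claim that the loops in the sector, based at $w=0$, are generated by loops with vanishing cycles $\delta_r$ of the following kind. The index $r$ is a root in $E_J$, the cycle $\delta_r$ lies over the sector in the $\ell$-plane, its germ at $\ell=0$ is $r$, and $(\delta_r,\delta_{r'})=(r,r')$.

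Put $\theta=\eps^{1/(a-1)}$, $\ell=\theta u$, $w=\theta\omega$ and $k=f/\ell^a$. On compact subsets of $\{u\neq0,\ |\arg u|<\pi,\ k\ne0\}$, the curve $\mathcal D$ converges, with its tangents, to the horizontal lines $k=\kappa_j$ with $a_j=a$. Our line becomes the graph of
\[
k_\omega(u)=(u-\omega)u^{-a}.
\]
This function has one critical point, $u=a\omega/(a-1)$. Its critical value $k_*(\omega)$ is a positive constant times $\omega^{1-a}$.

Let $I\subset(0,\infty)$ be a compact interval with the $\kappa_j$, $j\in J$, in its interior. Let $\mathcal N$ be a thin disc neighborhood of $I$ that contains no other $\kappa_j$. For $\omega>0$ with $k_*(\omega)\in I$, the component of $k_\omega^{-1}(I)$ through the critical point consists of a real segment and a compact part of the arc
\[
u=\omega e^{i\vartheta}\,\frac{\sin a\vartheta}{\sin(a-1)\vartheta},\qquad|\vartheta|<\pi/a .
\]
So for $\omega$ near the positive axis with $k_*(\omega)\in\mathcal N$, the corresponding component $\Omega_\omega$ of $k_\omega^{-1}(\mathcal N)$ is a disc that doubly covers $\mathcal N$. It varies continuously, and its boundary avoids $\mathcal D$. Every critical value in the sector occurs for such an $\omega$, with its singular point over $\Omega_\omega$.

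Choose $\omega_1>0$ so that $k_*(\omega_1)$ is the right endpoint of $I$. Join $\omega_1$ to the critical values by a distinguished system of paths within this range of $\omega$. The resulting vanishing cycles lie over $\Omega_{\omega_1}$, which is a thin neighborhood of a real segment.

Now contract the coordinate $u$ on $\Omega_{\omega_1}$ linearly to a positive constant, keeping $k$ fixed. This homotopy is transverse to the nearly horizontal branches of $\mathcal D$, and it keeps the boundary off $\mathcal D$. So the part of $\mathfrak B$ over $\Omega_{\omega_1}$ is diffeomorphic to the double cover of the part over a vertical copy of $\mathcal N$, branched along a smooth fiber. By Mayer--Vietoris, its middle homology consists of the doubles $\delta_r$ of the thimbles $r\in E_J$. As for any stabilization, its intersection form is $\pm(\langle r,r'\rangle+\langle r',r\rangle)$. A vanishing cycle has norm $2$, so the sign is positive and $r$ is a root.

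The cycle $\delta_r$ lies over two discs, on which $k$ is near the $\kappa_j$, $j\in J$, and over a real segment joining them. Its cross-section over that segment is $r$. Let $\omega$ decrease from $\omega_1$ to $0$. Then $k_*(\omega)$ increases, so the two discs stay disjoint. They remain in the sector, their boundaries and the segment avoid $\mathcal D$, and the disc next to $\ell=w$ shrinks to the origin. This proves the claim.

\smallskip
\noindent\textit{Step 3. The two generating sets.}
Take the cycles $\delta_r$ from all sectors. Two from the same sector have product $(r,r')$, of absolute value at most $2$. Two from different sectors meet only over $\ell=0$, so their product has absolute value at most $1$ by (A1). Transport them all along one ray outside the sectors to the circle $|w|=\rho/2$, and then to $w_0$. The resulting set $R_c$ generates $G_c$ and satisfies (1).

To define $R'_c$, transport the cycles of each sector along a ray just outside that sector, and then along the circle. Up to homotopy, the paths for different sectors lie in disjoint wedges. So $R'_c$ also generates $G_c$.

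\smallskip
\noindent\textit{Step 4. The germs.}
Suppose $\delta$ is the transport of $\delta_r$ along a noncritical ray of direction $\vartheta$. For $w$ on this ray and $y\in K$, take the thimble of $y$ over the outward segment from $\ell=w$ to $|\ell|=\rho$. This segment lies in the quadrant
\[
\arg\ell=\vartheta,\qquad\arg f=\vartheta+\arg\eps ,
\]
whose closure meets $\mathcal D$ only along $\Lambda$, by \eqref{eq:ray}. So these thimbles form a continuous family of relative cycles as $w\to0$. The limit has germ $\iota y\in E$. Here $\iota:K\to E$ is given by the thimbles of the critical value $f=0$ in a vertical line, as one sees by turning the segment inside the quadrant. In particular $\iota$ preserves Seifert forms and roots.

The intersection number of $\delta$ with this relative cycle does not depend on $w$. Computing it at $|w|=\rho/2$ and at $w=0$ gives
\begin{equation}\label{eq:compare}
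\langle\partial\delta,y\rangle=\pm\langle r,\iota y\rangle,
\end{equation}
up to the transposition and monodromy noted above. Now (2) follows from (A1).

For $\delta\in R'_c$, use the coordinates of Step 2, so that $\vartheta$ is small and nonzero. Consider a vertical line over a point of the ray. The branches in $J$ have argument near $a\vartheta$ there, while the thimbles of $\iota K$ leave $f=0$ in the direction $\vartheta$. Thus $E_J$ and $\iota K$ are represented over disjoint paths with neighboring ends. One of $\langle r,\iota y\rangle$ and $\langle\iota y,r\rangle$ therefore vanishes for all $y$. By (A1), the other equals $(r,\iota y)$. So the functional \eqref{eq:compare} is zero or $\pm(r,\iota y)$.

Write $r=b_i-b_j$. Each irreducible summand of $\iota K$ is spanned by the differences of the vectors in some block of the $b$'s, and the blocks are disjoint. By (A2), the restriction of each of $(b_i,\cdot)$ and $(b_j,\cdot)$ to $K$ is zero or has the form $\langle x,\cdot\rangle$ for a root $x$ of $K$. The Seifert form is unimodular, so (3) follows. \qed

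\section{Arithmeticity}\label{sec:arith}

\subsection{Odd Dimension}
Let $n$ be odd and suppose that $\Gamma$ is infinite. Then $n\ge3$, since for curves $\Gamma$ acts by permuting points.

\begin{lemma}\label{lem:cusp}
A cusp exists.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{lem:small}, every small set generates a finite group. Let $\mathcal F$ be the family of finite subgroups. If all pairs in $S$ generate finite groups, then $S$ is small. So $\mathcal F$ satisfies condition (1) of Proposition \ref{prop:max} with $k=3$. It satisfies condition (2) by Lemma \ref{lem:slice} and Proposition \ref{prop:local}. Hence $\Gamma$ is finite, a contradiction.
\end{proof}

Take a general plane $\PP^2\subset(\PP^N)^*$ and a torsion-free subgroup $O'\subset O(V_\Z)$ of finite index. The subgroup $\Gamma'=\Gamma\cap O'$ defines a finite cover of $\PP^2\cap U$. Compactify it to a smooth projective surface $M$ with a morphism $q:M\to\PP^2$. The local groups over the plane are finite, so they meet $\Gamma'$ trivially. The local system $V$ therefore extends to $M$, and we get a surjection $\pi_1(M)\to\Gamma'$.

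\begin{lemma}\label{lem:nocurve}
Let $M_0$ be a finite \'etale cover of $M$, and let $p:M_0\to C$ be a fibration onto a curve. Then $V$ has infinite monodromy on the general fiber $F$.
\end{lemma}

\begin{proof}
Write $q$ also for the map $M_0\to\PP^2$. Suppose the monodromy on $F$ is finite. Then it is finite on $q(F)\cap U$. The divisor $q^*q(F)$ has positive self-intersection, so one of its components $F'$ dominates $C$. Either $F'$ maps onto $q(F)$ or it is contracted to a point. In both cases the monodromy on its normalization is finite, in the second case because the local groups are finite. The image of $\pi_1(F)$ in $\pi_1(M_0)$ is normal. Together with the fundamental group of the normalization of $F'$, it generates a subgroup of finite index. So $\Gamma$ is finite, a contradiction.
\end{proof}

\begin{lemma}\label{lem:dim}
We have $\dim V\ge5$.
\end{lemma}

\begin{proof}
The local system $V$ carries a polarized variation of Hodge structure of even weight. It has more than one Hodge type, since $V$ contains a cusp and so is indefinite. There is no gap among its Hodge numbers, for otherwise Griffiths transversality would contradict irreducibility. So if $\dim V\le4$, the Hodge numbers are $(1,1,1)$ or $(1,2,1)$. The period domain then has dimension at most $2$. The components of its quotient by $O'$ are noncompact, because $V$ has a rational isotropic vector.

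The period map extends over the divisors where the local monodromy is trivial, so it is defined on all of $M$. Its image is compact, and hence has dimension at most $1$. If the image is a point, then $\Gamma'$ is trivial. If it is a curve, Stein factorization gives a fibration that contradicts Lemma \ref{lem:nocurve}.
\end{proof}

\begin{lemma}\label{lem:cox}
The group $\Gamma$ is not a Coxeter group.
\end{lemma}

\begin{proof}
Otherwise, apply Theorem \ref{thm:Py} to $\rho:\pi_1(M)\to\Gamma$. Let $N_0$ be the commutator subgroup of $\pi_1(M_0)$, and let $N_i$ be the kernel of the map to $\pi_1^{\rm orb}(C_i)$. Each $\rho(N_i)$ is infinite, by Theorem \ref{thm:deligne} for $i=0$ and by Lemma \ref{lem:nocurve} for $i\geq1$. Its Zariski closure is normalized by $SO(V)$, whose Lie algebra is simple by Lemma \ref{lem:dim}. So each closure contains $SO(V)$. The same is then true for the image of the iterated commutator $[\dots[[N_0,N_1],N_2],\dots]$. But this commutator lies in $\bigcap N_i\subseteq\ker\rho$.
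\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} for odd $n$]
By Lemmas \ref{lem:cusp} and \ref{lem:dim}, the standing assumptions of Section \ref{sec:refl} hold. If some full subspace satisfies the hypothesis of Proposition \ref{prop:grow}, we are done. Suppose that none does.

Let $\mathcal F$ be the family of tame subgroups. By Proposition \ref{prop:tame}, it contains the groups generated by small sets and satisfies condition (1) of Proposition \ref{prop:max} with $k=3$. By Lemma \ref{lem:slice} and Proposition \ref{prop:local}, it then satisfies condition (2). So $\Gamma$ is tame, and it preserves the class $[e]$ of a cusp.

By Lemma \ref{lem:class} and irreducibility, the interior of $[e]$ is a nonempty open convex cone that contains no line. The discrete group $\Gamma$ acts properly on such a cone. It is generated by reflections, and the mirror of $s_\delta$ meets the cone at $x+s_\delta x$ for any $x$ in the cone. A group that acts properly on a simply connected manifold and is generated by reflections is a Coxeter group (\cite{Vi}, \cite[Chapter 10]{Da}). This contradicts Lemma \ref{lem:cox}.
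\end{proof}

\subsection{Even Dimension}

\begin{proof}[Proof of Theorem \ref{thmA} for even $n$]
By Theorem \ref{thm:janssen}, it suffices to find two vanishing cycles with intersection number $1$. The sections over a general plane have singularities of type $A$. A general linear perturbation of a singularity $A_\nu$ realizes a distinguished basis by vanishing cycles of hyperplane sections. For $\nu\ge2$, such a basis contains the required pair, up to sign.

If only nodes occur, the local groups over the plane are abelian. Proposition \ref{prop:max}, with $k=2$ and the family of abelian subgroups, shows that $\Gamma$ is abelian. Commuting transvections have orthogonal vanishing cycles. So the form on $V$ is zero, which is impossible.
\end{proof}

\section{Tube Mapping}\label{sec:tube}

\begin{lemma}\label{lem:H1}
We have $H^1(\Gamma,V)=0$.
\end{lemma}

\begin{proof}
This is clear if $\Gamma$ is finite. If $n$ is even and $\dim V=2$, the pair found above shows that $\Gamma$ contains $-1$, which kills the cohomology. In all other cases, Theorem \ref{thmA} shows that $\Gamma$ is a lattice in a group with simple Lie algebra and real rank at least $2$. The first cohomology of such a lattice vanishes in every finite-dimensional representation in characteristic zero \cite[Chapter IX]{Ma}.
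\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $P=H_n(X,\Q)/H_n(Y,\Q)$. There is an exact sequence of $\pi_1(U)$-modules
\[
0\to P\to H_n(X,Y;\Q)\to V\to0,
\]
with trivial action on $P$. If $g\beta=\beta$, then $\tau(g,\beta)=g\tilde\beta-\tilde\beta$ for any lift $\tilde\beta$, up to a sign convention.

Let $\lambda:P\to\Q$ be a functional that kills all tubes over $\alpha$. We show that $\lambda=0$. Push the sequence out along $\lambda$ to obtain
\[
0\to\Q\to\widetilde V\to V\to0 .
\]
The stabilizer of $\alpha$ fixes a lift $\tilde\alpha\in\widetilde V$. The kernel of $\pi_1(U)\to\Gamma$ is normal and lies in this stabilizer, so it fixes every translate of $\tilde\alpha$. By irreducibility, these translates and $\Q$ span $\widetilde V$. Hence $\widetilde V$ is a $\Gamma$-module.

Its extension class lies in $H^1(\Gamma,V^*)\cong H^1(\Gamma,V)$, which vanishes by Lemma \ref{lem:H1}. So the extension splits, and $\lambda$ kills $\tau(g,\beta)$ for all $\beta\in V$ and all $g$ fixing $\beta$. These classes span $P$ by Schnell's theorem \cite[Theorem 1]{Sch}. Therefore $\lambda=0$.
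\end{proof}

\end{document}
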